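\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathfrak M}\newcommand{\fC}{\mathfrak C}\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fN}{\mathfrak N}\newcommand{\fS}{\mathfrak S}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\X}{\mathfrak X}\newcommand{\Y}{\mathfrak Y}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}
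\newcommand{\sH}{\mathsf H}\newcommand{\sZ}{\mathsf Z}\newcommand{\rB}{\mathrm B}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}\ }
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\LL}{L}\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\GL}{GL}

\title[Dolbeault geometric Langlands for surfaces]{The Dolbeault geometric Langlands correspondence for surfaces with nef anticanonical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Toda's Dolbeault geometric Langlands-type conjecture for every smooth quasi-projective surface with nef anticanonical divisor, in every curve class and for every stability condition. It identifies coherent sheaves on the derived stack of semistable one-dimensional sheaves with the limit category of the stack of all pure one-dimensional sheaves. The equivalence is linear over the derived space of divisors and exchanges the quasi-BPS categories. For the cotangent bundle of a curve, it gives the conjecture of P\u adurariu--Toda for $\GL_r$ over the entire Hitchin base, including the nilpotent cone.

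The proof does not extend the Poincar\'e sheaf. We build the equivalence from two theta line bundles and the top exterior power of the Hecke functor, which we show to be invertible on sheaves with bounded weights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $S$ be a smooth quasi-projective surface over an algebraically closed field $k$ of characteristic zero. Assume that $-K_S$ is nef, i.e.\ $K_S\cdot C\le 0$ for every complete curve $C\subset S$. For a non-zero effective class $\beta$ of complete curves and $\chi\in\bZ$, let
\[
\M(\beta,\chi)\to\rB
\]
be the derived stack of compactly supported pure one-dimensional sheaves $G$ with $([G],\chi(G))=(\beta,\chi)$, together with its map to the derived scheme of effective divisors. We prove the following.

\begin{mainthm}
The Dolbeault geometric Langlands-type conjecture of Toda \cite[Conjectures~1.1 and~1.3]{T4} holds for $S$, for all numerical data and all stability conditions.
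\end{mainthm}

Two comments on the scope of the theorem:
\begin{itemize}
\item For $S=\mathrm{Tot}_C(\Omega_C)$ it is the Dolbeault geometric Langlands conjecture for $\GL_r$ of \cite{PT}, with no restriction on the spectral curves.
\item It applies to all del Pezzo, K3, abelian and Enriques surfaces, and to minimal resolutions of Kleinian singularities. The class $\beta$ need not contain a reduced curve, and $\M(\beta,\chi)\to\rB$ need not be flat.
\end{itemize}

\subsection{The Dolbeault geometric Langlands conjecture for surfaces}
Donagi--Pantev \cite{DP} proposed a classical limit of the geometric Langlands correspondence for Higgs bundles. The relevant stacks are not quasi-compact, and to deal with this P\u adurariu--Toda \cite{PT} introduced \emph{limit categories}. Toda \cite{T3,T4} extended them to sheaves on surfaces. For a real divisor $\delta$, the limit category
\[
\IndL(\M(\beta,\chi))_\delta\subset\IndCoh(\M(\beta,\chi))
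\]
is defined by a weight condition at each graded sheaf $G=\bigoplus_iG^{(i)}$. For a perfect complex, the condition is that the weights of its fiber at $G$ lie in
\[
\sum_i i\,\delta\cdot[G^{(i)}]+\Bigl[-\frac\eta2,\frac\eta2\Bigr],\qquad
\eta=\sum_{i>j}(i-j)[G^{(i)}]\cdot[G^{(j)}].
\]
The subcategory of compact objects is denoted by $\LL(-)_\delta$.

Let $\sigma=B+\sqrt{-1}H$ be a complexified ample class. For $n\in\bZ$ put
\[
\theta_n=B+\frac{n-B\cdot\beta}{H\cdot\beta}H,\qquad
\kappa=\frac12(K_S+\beta),\qquad n_\beta=n+\kappa\cdot\beta .
\]
A sheaf of class $(\beta,n)$ is $\sigma$-semistable if $\chi(G')\le\theta_n\cdot[G']$ for all its subsheaves $G'$. The twist in the conjecture is $\theta_w+\kappa$. With this twist, the Deligne pairing with a line bundle of class $(\beta,w)$ satisfies the weight condition exactly when the line bundle is semistable. The two \emph{quasi-BPS categories} are
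\[
\bT^+=\LL(\M(\beta,\chi)^{\sst})_{\theta_w+\kappa},\qquad
\bT^-=\LL(\M(\beta,w)^{\sst})_{-\theta_\chi-\kappa}.
\]
The first is embedded in the limit category by the left adjoint $j_!$ of restriction. The precise form of the Main Theorem is as follows, where $\cN$ refers to nilpotent singular support \cite{AG}.

\begin{thm}\label{thm:main}
For all $\sigma,\beta,\chi,w$ there is a $\rB$-linear equivalence
\[
\Phi\colon\IndCoh(\M(\beta,w)^{\sst})_{-\chi_\beta}\xrightarrow{\ \sim\ }\IndL(\M(\beta,\chi))_{\theta_w+\kappa}.
\]
It restricts to equivalences $\Coh\simeq\LL$ and $\Coh_\cN\simeq\LL_\cN$, and to an equivalence $\bT^-\simeq j_!\bT^+$.
\end{thm}

If neither side has strictly semistable sheaves, the last assertion is a twisted derived equivalence between the moduli spaces of stable sheaves of Euler characteristics $w$ and $\chi$. For Higgs bundles we obtain \cite[Conjecture~1.1]{T2} for $\GL_r$.

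\begin{cor}\label{cor:higgs}
For a smooth projective curve of genus at least two and all $r,\chi,w$, there is an equivalence, linear over the Hitchin base,
\[
\IndCoh_\cN(\mathrm{Higgs}_{\GL_r}(w)^{\sst})_{-\chi}\simeq\IndL_\cN(\mathrm{Higgs}_{\GL_r}(\chi))_w .
\]
The same holds without the singular support condition.
\end{cor}

\subsection{Integral curves and beyond}
Over integral curves the conjecture follows from Arinkin's autoduality of compactified Jacobians \cite{Ar}. Melo--Rapagnetta--Viviani \cite{MRV} extended autoduality to fine compactified Jacobians of reduced curves. For Higgs bundles, Toda proved the conjecture for $\GL_2$ over reduced spectral curves \cite{T1}, and for groups of type $A$ over spectral curves with type $A$ singularities \cite{T2}. A proof by P\u adurariu--Toda for $L$-twisted $\GL_2$-Higgs bundles with $\deg L>2g$, over the whole base, is announced in \cite{T4}. For general $S$, the two sides are known to have semiorthogonal decompositions with the same index set \cite{BPT,T4}.

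The arguments of \cite{T1,T2} start from the Cohen--Macaulay extension of the Poincar\'e bundle, which is controlled by its restriction to smooth and nodal curves. For a general pair $(S,\beta)$ there are no such curves. We use Arinkin's sheaf only on a single integral curve, to start an induction. We do not compare $\Phi$ with the functor of \cite{T2}, and we do not treat the compatibility with Wilson operators conjectured in \cite{T4}.

\subsection{The key ingredients of this paper}
On a Jacobian, Mukai's action of $\mathrm{SL}_2(\bZ)$ \cite{Mu} factors the Fourier transform into three operations: tensor product with a theta bundle, convolution with a theta bundle, and tensor product again. The convolution is the top exterior power of a Hecke functor. In this form it makes sense on any curve, and we call it the \emph{averaging functor} $\Av$. The proof has three parts.
\begin{enumerate}
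\item We work in the category $\cC$ of coherent sheaves on $\M(\beta,\chi)$ whose weights are uniformly bounded. A maximum principle shows that weights do not accumulate when a sheaf is extended across infinitely many strata (Proposition~\ref{prop:max}).
\item We show that $\Av$ is an equivalence on $\cC$. It shears the degree and weight of Eisenstein objects by $(\chi_1,u)\mapsto(\chi_1+u,u)$, up to a constant (Theorem~\ref{thm:av}).
\item After a theta twist, each side of Theorem~\ref{thm:main} is the orthogonal in $\Ind\cC$ of the Eisenstein objects in a half-plane (Theorem~\ref{thm:loc}). The shear carries one half-plane to the other.
\end{enumerate}

The functor $\Av$ and the vanishing of higher exterior powers are modelled on the averaging functors of \cite{FGV,Ga}. Its kernel comes from Ginzburg's theorem on the isospectral commuting variety \cite{Gi}. Eisenstein objects are coherent analogues of compactified Eisenstein series \cite{La,BG}. The weight conditions go back to \cite{SVdB,HLS}, and top-weight constant terms are used as coproducts in \cite{Pa}. Hecke actions on limit categories were constructed in \cite{PT,T4}, and Hecke operators are used in \cite{DHKSV} to prove cohomological $\chi$-independence.

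\subsection{Notation and conventions}
Stacks and functors, including $\Hom$, are derived. Our stacks are locally quotients of quasi-projective derived schemes by linear groups. For ind-coherent sheaves we follow \cite{DG,GR}. On a stack which is not quasi-compact, $\Coh$ consists of the objects which are coherent on each quasi-compact open substack. Sheaves on a product of moduli stacks are assumed to have a single weight for the scalar automorphisms of each factor. We write $\mathbb D$ for Serre duality and $\Sigma_n$ for the symmetric group.

We fix a smooth projective $\overline S\supset S$ and a smooth connected very ample curve $\Gamma\subset\overline S$ with $\Gamma^2>\Gamma\cdot\beta$. Thus $\Gamma$ is not contained in the support of any sheaf that we consider. In Sections~\ref{sec:prelim}--\ref{sec:av}, the letter $\beta$ may denote any effective summand of the given class.

\section{Preliminaries}\label{sec:prelim}
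In this section we express the weight conditions through constant terms, and recall the window theorem.

\subsection{Moduli stacks and Hall products}
For $\gamma=(\beta,\chi)$, let $\fC(\gamma)\supset\M(\gamma)$ be the stack of all compactly supported sheaves of dimension at most one and class $\gamma$. Put $\fQ_n=\fC(0,n)$. These stacks are quasi-smooth, with tangent complex $\Hom(G,G)[1]$, and $\chi(G,G')=-[G]\cdot[G']$.

The stack of exact sequences $0\to G'\to G\to G''\to0$ has a projective map $p$ to $\fC(\gamma)$. It also has a quasi-smooth map $q$ to $\fC(\gamma')\times\fC(\gamma'')$, with $\bT_q=\Hom(G'',G')[1]$. The Hall product $m=p_*q^*$ is associative \cite{PS}, and we write $E'*E''=m(E'\boxtimes E'')$. Note that $m(E)|_{\M(\gamma)}$ depends only on the restriction of $E$ to $\M(\gamma')\times\fC(\gamma'')$.

We often carry along a \emph{parameter stack} $\Y$. This is a product of a smooth variety and of open substacks of stacks $\fC(\gamma_i)$.

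\subsection{Limit categories}
Let $x$ be a point of a quasi-smooth stack $\X$, with obstruction space $V$, and let $T\to\mathrm{Aut}(x)$ be a map from a torus. A minimal $T$-equivariant presentation at $x$ gives a quasi-smooth \emph{regularization} $f\colon V[-1]/T\to\X$. For $K\in\Coh(\X)$, let $K_x\in\Coh(BT)$ be the push-forward of $f^*K$. For a cocharacter $\nu$ of $T$, define the \emph{height}
\begin{equation}\label{eq:ht}
\hgt(K,\nu)=\mathrm{wt}^{\max}_\nu(K_x)-c_1\bigl((V^\vee)^{\nu>0}\bigr)-\tfrac12\eta(\nu),\qquad
\eta(\nu)=c_1(\nu^*\mathbb L_\X^{>0}).
\end{equation}
Here $c_1$ is the sum of the weights. The height is $-\infty$ if and only if $x$ is outside the support of $K$. Otherwise it is a continuous, piecewise linear, positively homogeneous function of $\nu$. In a distinguished triangle, the height of each term is at most the maximum of the other two.

Now let $\X$ be one of our moduli stacks, so that a graded point $\nu$ is a graded sheaf $\bigoplus G^{(i)}$. Call two commuting gradings \emph{compatible} if they never order two summands in strictly opposite ways. The last two terms of \eqref{eq:ht} are additive on compatible gradings, so
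\begin{equation}\label{eq:subadd}
\hgt(K,\nu+\nu')\le\hgt(K,\nu)+\hgt(K,\nu')\qquad\text{for compatible }\nu,\nu'.
\end{equation}

For an additive real function $\delta$ of the class $\gamma$, for instance a divisor, put $\delta(\nu)=\sum i\,\delta(G^{(i)})$ and $\hgt^\delta=\hgt-\delta$. For a quasi-compact open substack $U$, the definition of \cite{PT,T3} reads
\[
\LL(U)_\delta=\{K\in\Coh(U):\hgt^\delta(K,\nu)\le0\text{ for all }\nu\}.
\]
The lower bound on the weights is the condition for $-\nu$. The category $\IndL(\M(\gamma))_\delta$ consists of the ind-coherent sheaves whose restriction to every $U$ lies in $\Ind\LL(U)_\delta$.

\begin{defn}
Let $\|K\|$ be the supremum of $\hgt(K,\nu)$ over the graded points whose weights all lie in $\{0,1\}$ or all lie in $\{0,-1\}$. We call $K$ \emph{bounded} if $\|K\|<\infty$. On $\Y\times\X$, we write $\|K\|_\X$ for the supremum over those graded points which are trivial on $\Y$. Let $\cC(\gamma)_v\subset\Coh(\M(\gamma))$ be the category of bounded objects of weight $v$.
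\end{defn}

By \eqref{eq:subadd}, $\hgt(K,\nu)\le2a\|K\|$ when the weights of $\nu$ lie in $[-a,a]$.

\subsection{Constant terms}
Let $\X$ be quasi-smooth and $Z$ an open substack of its stack of graded points. Let $Z\xleftarrow{q}\fS\xrightarrow{p}\X$ be the corresponding stack of filtered points. The \emph{constant term} is the continuous functor $\CT=q_*p^!$. We write $\CT(K)_a$ for its summand of weight $a$, and put
\[
\CT_u(K)=\CT(K)_{u-\eta/2}.
\]
The next lemma is proved in Subsection~\ref{subsec:ct}.

\begin{lemma}\label{lem:ct}
\begin{enumerate}
\item For coherent $K$, each $\CT_u(K)$ is coherent, and locally on $Z$ it vanishes for $u\gg0$. The height $\hgt(K,\nu)$ is the largest $u$ such that $\nu$ lies in the support of $\CT_u(K)$. In particular it is upper semicontinuous.
\item Let $f\colon\X'\to\X$ be quasi-smooth, inducing $f_Z\colon Z'\to Z$. If $\CT(K)$ has weights $\le a$, then $\CT(f^*K)$ has weights $\le a+c_1(\bT_f^{<0})$. Its summand of this weight is $f_Z^*\CT(K)_a\otimes\det\bT_f^{<0}[-\operatorname{rank}\bT_f^{<0}]$.
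\item Let $f\colon\X'\to\X$ be projective, and let $f_\alpha\colon Z'_\alpha\to Z$ be the components of the preimage of $Z$. If $\CT(K)$ has weights $\le a$ on every $Z'_\alpha$, then so does $\CT(f_*K)$. Moreover $\CT(f_*K)_a$ has a filtration with graded pieces $f_{\alpha*}\CT(K)_a$.
\end{enumerate}
\end{lemma}

Applying (2) to $q$ and (3) to $p$ gives the following. The first part is a pointwise form of \cite[Proposition~3.13]{T3}.

\begin{cor}\label{cor:hall}
Let $E\in\Coh(\Y\times\fC(\gamma')\times\fC(\gamma''))$.
\begin{enumerate}
\item We have
\[
\hgt(m(E),\nu)\le\max_{\nu'}\Bigl\{\hgt(E,\nu')+\frac12\sum_ii\bigl([G'^{(i)}]\cdot\beta''-\beta'\cdot[G''^{(i)}]\bigr)\Bigr\},
\]
where $\nu'$ runs over the graded exact sequences with middle term $\nu$.
\item Suppose that $\beta''=0$, and that $Z$ consists of sheaves $G_1\oplus G_2$ with weights $(1,0)$. If $\hgt(E,\nu')\le u$ for all $\nu'$ over $Z$, then $\CT_u(m(E))$ has a finite filtration with graded pieces
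\[
(m\times m)\bigl(\CT_u(E)\otimes\det\Hom(G_1'',G_2')^{-1}\bigr),
\]
indexed by the length of $G_1''$.
\end{enumerate}
\end{cor}

We write $\CT_{\gamma_1,u}$ for the constant term along $G_1\oplus G_2$, with weights $(1,0)$ and $G_1$ of class $\gamma_1$. Here $\eta=\beta_1\cdot\beta_2$. For $X\in\IndCoh(\M(\gamma))$ it lives on $\M(\gamma_1)\times\M(\gamma_2)$.

The functor $E\mapsto m(E)|_{\M(\gamma)}$ on $\M(\gamma_1)\times\fC(\gamma_2)$ has a right adjoint, namely the constant term of the $*$-extension of $X$ to $\fC(\gamma)$. We denote its weight summands by $\overline{\CT}_{\gamma_1,u}(X)$. Pass to right adjoints in the associativity of $m$, and note that an extension with pure quotient is pure exactly when its subsheaf is. This gives two rules.
\begin{itemize}
\item[(A1)] Along $G_2'\subset G_2$ with pure quotient, $\CT_{\gamma_2',u'}$ kills $\overline{\CT}_{\gamma_1,u}(X)$ if $\CT_{\gamma_1+\gamma_2',\,u+u'-\beta_1\beta_2'/2}(X)=0$.
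\item[(A2)] Along $G_1'\subset G_1$ with pure quotient, $\CT_{\gamma_1',u'}$ kills $\CT_{\gamma_1,u}(X)$ if $\CT_{\gamma_1',\,u'+\beta_1'\beta_2/2}(X)=0$.
\end{itemize}

\subsection{The window theorem}
We use Halpern-Leistner's theorem in the following form.

\begin{thm}[{\cite[Theorem~3.3.1]{HL}}]\label{thm:window}
Let $\fS\subset U$ be a $\Theta$-stratum in a quasi-compact quasi-smooth stack, with center $Z$ and canonical grading $\lambda$. Assume that the obstruction spaces along $Z$ have $\lambda$-weights $\le0$ and that $\eta(\lambda)=\eta(-\lambda)$. Let $u\in\mathbb R$ and $K\in\Coh(U)$. The inequalities below are imposed at all points of $Z$.
\begin{itemize}
\item[(W1)] If $\hgt(K,-\lambda)\le-u$, and $X\in\IndCoh(U)$ has $\CT_{u'}(X)=0$ for $u'\ge u$, then $\Hom_U(K,X)=\Hom_{U\setminus\fS}(K,X)$.
\item[(W2)] Restriction is an equivalence from $\{K:\hgt(K,\lambda)<u,\ \hgt(K,-\lambda)\le-u\}$ to $\Coh(U\setminus\fS)$.
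\item[(W3)] We have $\hgt(p_*q^*\CT_u(K),\pm\lambda)\le\pm u$. If $\hgt(K,\lambda)\le u$, then the cone $K'$ of $p_*q^*\CT_u(K)\to K$ has $\hgt(K',\lambda)<u$.
\end{itemize}
\end{thm}

Indeed, the two conditions in (W2) say that $p^!K$ has weights $<u-\eta/2$ and that $p^*K$ has weights $\ge u-\eta/2$. The semiorthogonal decomposition of \cite{HL} gives (W2) and (W3), and its ind-completion gives (W1).

We apply this to stratifications by torsion pairs. For a real divisor $\theta$ put $d_\theta(\beta,\chi)=\chi-\theta\cdot\beta$. Let $\cT$ consist of the sheaves all of whose non-zero quotients have $d_\theta>0$. Let $\cF$ consist of the sheaves all of whose subsheaves have $d_\theta\le0$. Every sheaf fits into a unique sequence
\[
0\to G_+\to G\to G_-\to0,\qquad G_+\in\cT,\quad G_-\in\cF,
\]
where $G_+$ is the smallest subsheaf maximizing $d_\theta$. We also allow $\theta=\infty$. Then $\cT$ consists of the zero-dimensional sheaves, $\cF$ of the pure ones, and $d_\infty=\chi$.

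Membership in $\cT$ or in $\cF$ is an open condition. As $-K_S$ is nef, tensoring with $K_S$ preserves $\cF$. Hence $\Ext^2(G_-,G_+)=0$ by Serre duality. This is our only use of the hypothesis on $S$.

Let $\X=\M(\gamma)$ or $\fC(\gamma)$. Under specialization the pair $(d_\theta(G_+),-\Gamma\cdot[G_+])$ increases strictly in the lexicographic order, unless the class $\gamma_+$ of $G_+$ is unchanged. Enumerating the classes $\gamma_+$ accordingly, we get
\[
\X=U_0\sqcup\fS_1\sqcup\fS_2\sqcup\cdots,\qquad U_i=U_0\sqcup\fS_1\sqcup\dots\sqcup\fS_i .
\]
Each $U_i$ is open, and quasi-compact if $\theta\ne\infty$. There are two cases for $U_0$.
\begin{itemize}
\item \emph{Case $\cF$:} if $d_\theta(\gamma)\le0$, or if $\theta=\infty$ and $\beta\ne0$, then $U_0$ is the locus $G\in\cF$.
\item \emph{Case $\cT$:} otherwise $U_0$ is the locus $G\in\cT$.
\end{itemize}
Each $\fS_i\subset U_i$ is a $\Theta$-stratum. Its center consists of the sheaves $G_+\oplus G_-$, with $\lambda=(1,0)$, and Theorem~\ref{thm:window} applies. It also applies with parameters and for $\theta=\infty$: exhaust $\Y$ by quasi-compact open substacks, and $\X$ by the loci $G\in\cT$ for the divisors $-a\Gamma$, $a\gg0$.

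Using (W2) on each stratum in turn, we define
\[
j^{\delta,u}\colon\Coh(\Y\times U_0)\to\Coh(\Y\times\X)
\]
as the extension with $\hgt^\delta(\,\cdot\,,\lambda)<u$ and $\hgt^\delta(\,\cdot\,,-\lambda)\le-u$ on all centers. We write $j^u=j^{0,u}$.

\section{Weight estimates of window extensions}
In this section we bound the heights of a window extension at all graded points. We then decompose bounded objects into Eisenstein objects.

\subsection{A maximum principle}
Fix $\theta$. For a graded point $\nu=(\nu_\Y,\bigoplus G^{(i)})$ of $\Y\times\X$, put
\[
I_+(\nu)=\{i:G^{(i)}\notin\cF\},\qquad I_-(\nu)=\{i:G^{(i)}\notin\cT\}.
\]
The function $\delta$ is evaluated on the factor $\X$ only.

\begin{prop}\label{prop:max}
Let $K\in\Coh(\Y\times U_n)$ satisfy $\hgt^\delta(K,\pm\lambda)\le\pm u$ on all centers, and let $\nu$ be a graded point in its support. Then there are $s\in\{0\}\cup(I_-(\nu)-I_+(\nu))$ and a graded point $\nu'$ with
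\[
I_+(\nu')\subset I_+(\nu)+s,\qquad I_-(\nu')\subset I_-(\nu),
\]
and with $\nu'_\Y$ in any prescribed neighborhood of $\nu_\Y$, such that one of the following holds:
\begin{itemize}
\item[(a)] $\nu'$ lies over $U_0$, and $\hgt^\delta(K,\nu)\le\hgt^\delta(K,\nu')-us$;
\item[(b)] $\nu'$ lies on a center, and $\hgt^\delta(K,\nu)\le\lim_{t\to\infty}\bigl(\hgt^\delta(K,\nu'+t\lambda)-ut\bigr)-us$.
\end{itemize}
Case \textup{(b)} does not occur on a center where $\hgt^\delta(K,\lambda)<u$.
\end{prop}

\begin{proof}
The last assertion holds because the limit is then $-\infty$. For the rest we use induction on the stratum containing $\nu$. There is nothing to prove over $U_0$.

Let $\nu$ lie over $\fS_i$. Specializing $G$ to $G_+\oplus G_-$ does not change $I_\pm$ and does not lower the height. So we may assume that $\nu$ lies at a point $z$ of the center and commutes with $\lambda$. Consider the piecewise linear function
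\[
\phi(t)=\hgt^\delta(K,\nu+t\lambda)-ut.
\]
By hypothesis its slope is $\le0$ for $t\gg0$ and $\ge0$ for $t\ll0$, so it attains a maximum. If it does so for arbitrarily large $t$, then (b) holds with $s=0$. Otherwise let $s_0$ be the largest point where the maximum is attained. The slope of $\phi$ drops strictly at $s_0$.

Put $\mu=\nu+s_0\lambda$, rescaled to be integral if necessary. Let $Z'$ be the stack of graded points near $\mu$, and let $E$ be the top summand of $\CT(K)$ near $\mu$. Apply Lemma~\ref{lem:ct}(2) to a regularization at $z$. It shows that $E_z$ is the part of $K_z$ of maximal $\mu$-weight, up to a character. Comparing with \eqref{eq:ht}, the change of slope at $s_0$ is $\hgt(E,\lambda)+\hgt(E,-\lambda)$. Therefore
\begin{equation}\label{eq:kink}
\hgt(E,\lambda)+\hgt(E,-\lambda)<0\quad\text{at }z .
\end{equation}

Apart from parameters, $Z'$ is a product of moduli stacks, one for each weight of $\mu$. Let $\fS'\subset Z'$ be the product of the strata containing $z$. It is a $\Theta$-stratum with grading $\lambda$. After shrinking its center around $z$, \eqref{eq:kink} says that $E$ lies in a window as in (W2). As $E\ne0$ at $z$, it is not supported on $\fS'$ in any neighborhood of $z$.

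So there is a graded point $\mu'\notin\fS'$ in the support of $E$, arbitrarily near $\mu$. It lies over $U_{i-1}$, and $\hgt^\delta(K,\mu')\ge\hgt^\delta(K,\mu)$. By openness of $\cT$ and $\cF$,
\[
I_+(\mu')\subset I_+(\nu)+s_0,\qquad I_-(\mu')\subset I_-(\nu).
\]
Since $\fS'$ is not open near $z$, some graded piece of $\mu$ lies in neither $\cT$ nor $\cF$. Thus $s_0\in I_-(\nu)-I_+(\nu)$. Finally
\[
\hgt^\delta(K,\nu)=\phi(0)\le\phi(s_0)\le\hgt^\delta(K,\mu')-us_0 .
\]
The induction hypothesis for $\mu'$ gives $s'$ and $\nu'$. Then $s=s_0+s'$ again lies in $I_-(\nu)-I_+(\nu)$, and the proposition follows.
\end{proof}

The point of the proposition is that $\nu'$ has weights in a fixed range, however many strata have been crossed.

For $A\in\Coh(\Y\times U_0)$ of weight $v$ on $U_0$, put $j_\delta A=j^{\delta,0}A$ in case $\cF$ and $j_\delta A=j^{\delta,v-\delta(\gamma)}A$ in case $\cT$. Call $\nu$ \emph{adapted} if $I_-(\nu)\subset\{0\}$ in case $\cF$, and if $I_+(\nu)\subset\{0\}$ in case $\cT$. This is an open condition.

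\begin{cor}\label{cor:ext}
\begin{enumerate}
\item If $A$ is bounded and $\delta$ is a divisor, then $j^{\delta,u}A$ is bounded.
\item If $\nu$ is adapted and lies in the support of $j_\delta A$, then
\[
\hgt(j_\delta A,\nu)\le\delta(\nu)+\hgt(A,\nu'')
\]
for some $\nu''$ which is trivial on $U_0$, with $\nu''_\Y$ arbitrarily near $\nu_\Y$. The inequality can be made strict if $\nu$ is non-trivial on $\X$, with weights in $\{0,1\}$ in case $\cF$, or in $\{0,-1\}$ in case $\cT$.
\end{enumerate}
\end{cor}

\begin{proof}
Only case (a) of Proposition~\ref{prop:max} occurs. In (1) we have $|s|\le1$, and $\nu'$ has weights in $[-2,2]$. In (2), $\nu'$ is trivial on $U_0$ in case $\cF$, and is the scalar $s$ in case $\cT$. This gives the inequality.

For strictness, replace $\delta$ by $\delta-\varepsilon d$, where $d=d_\theta$ in case $\cF$ and $d=d_{\theta+\Gamma}$ in case $\cT$. This lowers each window slightly. Heights lie in $\frac12\bZ$, so for small $\varepsilon>0$ the extension is unchanged on a given $U_n$. Since $d(\nu)>0$, the inequality becomes strict.
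\end{proof}

\subsection{Eisenstein objects}
For $E\in\Coh(\Y\times\M(\gamma))$, let $\widetilde E\in\Coh(\Y\times\fC(\gamma))$ be the extension $j^0E$ for $\theta=\infty$. We call objects of this form \emph{narrow}.

\begin{defn}
Let $\gamma=\gamma_1+\gamma_2$ with $\beta_1,\beta_2\ne0$. Let $E\in\Coh(\M(\gamma_1)\times\M(\gamma_2))$ be bounded, of weight $u-\frac12\beta_1\beta_2$ on the first factor, and let $\widetilde E$ be its narrow extension in the second variable. We call
\[
\Eis(E)=m(\widetilde E)|_{\M(\gamma)}
\]
an \emph{Eisenstein object of type} $(\gamma_1,u)$.
\end{defn}

It is bounded by Corollaries~\ref{cor:ext}(1) and~\ref{cor:hall}(1). Every sheaf in its support has a subsheaf of class $\gamma_1$.

Consider a stratum $\fS_i\subset\X$ with classes $\gamma_\pm$. Let $E$ be a coherent sheaf on the product of $\Y$ with its center, of $\lambda$-weight $u-\frac12\beta_+\beta_-$. Extend $E$ in the variable $G_+$ by $j_\delta$ with $\delta=-\frac12\beta_-$, allowing torsion only if $\X=\fC(\gamma)$. Then extend it in the variable $G_-$ to $\fC(\gamma_-)$ by $j_\delta$ with $\delta=\frac12\beta_+$. Denote the result by $\widehat E$.

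\begin{lemma}\label{lem:hat}
The object $\widehat E$ is narrow in the last variable. The object $m(\widehat E)$ equals $p_*q^*E$ over $U_i$. On all later centers it satisfies $\hgt(\,\cdot\,,\lambda)<u$ and $\hgt(\,\cdot\,,-\lambda)\le-u$.
\end{lemma}

\begin{proof}
Zero-dimensional sheaves lie in $\cT$, so the first claim follows from Corollary~\ref{cor:ext}(2). The second holds because a subsheaf of class $\gamma_+$ of a sheaf $G\in U_i$ must be $G_+$.

Let $G_1\oplus G_2$ lie on a later center, with $G_1\in\cT$ and $G_2\in\cF$. Take a graded subsheaf $G_1'\oplus G_2'$ of class $\gamma_+$, with quotient $G_1''\oplus G_2''$. Then $G_2'\in\cF$ and $G_1''\in\cT$, and they are not both zero. So the grading of the quotient is adapted, and the grading of the subsheaf is adapted after subtracting the scalar $1$. Two applications of Corollary~\ref{cor:ext}(2) give
\[
\hgt(\widehat E,\pm\lambda)\le\pm\Bigl(u-\tfrac12\beta_+\beta_-+\tfrac12\beta_-[G_2']+\tfrac12\beta_+[G_1'']\Bigr),
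\]
strictly for the upper sign. The correction in Corollary~\ref{cor:hall}(1) is $\pm\frac12([G_1']\beta_--\beta_+[G_1''])$. The sum of the two expressions is $\pm u$.
\end{proof}

Suppose that $\X=\M(\gamma)$, $\Y$ is a point and $\theta\ne\infty$. Then the center is quasi-compact, so $E$ is bounded and $m(\widehat E)$ is an Eisenstein object of type $(\gamma_+,u)$.

\begin{lemma}\label{lem:peel}
Let $u\in\frac12\bZ$, and let $K\in\Coh(\Y\times\X)$ satisfy $\hgt(K,\lambda)\le u$ on all centers. Let $E_i=\CT_u(K)$ on the $i$-th center. There are a triangle $D\to K\to K'$ and maps $D\to D_i\to D_{i-1}$, with $D_0=0$, such that:
\begin{enumerate}
\item $\hgt(K',\lambda)<u$ and $\hgt(D,\pm\lambda)\le\pm u$ on all centers;
\item $D\to D_i$ is an isomorphism over $U_i$, and the fiber of $D_i\to D_{i-1}$ is $m(\widehat E_i)$;
\item if $K$ is bounded, then so is $D$, and $\sup_i\|D_i\|<\infty$.
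\end{enumerate}
\end{lemma}

\begin{proof}
Set $D=0$ over $U_0$, and suppose that $D\to K$ is given over $U_{i-1}$. Extend $D$ to $D^\circ$ over $U_i$ by (W2) with parameter $u+\frac14$. By (W1) the map extends to $D^\circ\to K$. Apply (W3) to its cone to obtain $K'$, and let $D$ be the fiber of $K\to K'$. Then (1) holds, and $\CT_u(D)=E_i$.

Let $D_i$ be the extension of $D|_{U_i}$ with parameter $u$ on all later strata. The maps exist by (W1). By (W2) and (W3), the fiber of $D_i\to D_{i-1}$ is $p_*q^*E_i$ over $U_i$. It lies in the window on the later strata, so it is $m(\widehat E_i)$ by Lemma~\ref{lem:hat}.

For (3), apply Proposition~\ref{prop:max} to $D$ or $D_i$, at one of the graded points defining $\|\cdot\|$. Only case (b) occurs, and for $D_i$ it occurs only over $U_i$, where $D_i=D$. Since $\hgt(K',\lambda)<u$, the limit in (b) for $D$ equals that for $K$. The weights of $\nu'$ lie in $[-2,2]$, so $\nu'+4\lambda$ is compatible with $\lambda$. By \eqref{eq:subadd} the limit is at most $\hgt(K,\nu'+4\lambda)-4u$. This is bounded in terms of $\|K\|$ and $u$.
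\end{proof}

\section{The averaging functor}\label{sec:av}
In this section we construct the top exterior power of the Hecke functor, prove that it is invertible on bounded objects, and compute it on Eisenstein objects.

\subsection{The kernels}
Let $\cR_1$ on $\fQ_1\times S$ be the structure sheaf of $\fQ_1^{\mathrm{cl}}=S\times B\mathbb G_m$, embedded as a graph. Put
\[
\cR_n=\cR_1*\dots*\cR_1\in\Coh(\fQ_n\times S^n).
\]
Let $\fN_n$ be the normalization of $(\fQ_n)_{\mathrm{red}}$.

\begin{thm}[{\cite[Theorems~1.3.3, 1.3.4 and Sections~3--4]{Gi}}]
The complex $\cR_n$ is concentrated in degree zero. It is the structure sheaf of the normalization of $(\fQ_n\times_{\Sym^nS}S^n)_{\mathrm{red}}$, and it is Cohen--Macaulay.
\end{thm}

The statement is \'etale local on $S$. For $S=\mathbb A^2$, the complex $\cR_n$ is the push-forward from the derived stack $\{(x,y)\in\mathfrak b^2:[x,y]=0\text{ in }\mathfrak n\}/B$, where $B\subset\GL_n$ is a Borel subgroup. This stack is Ginzburg's DG resolution.

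Thus $\cR_n$ is a $\Sigma_n$-equivariant sheaf on $\fN_n\times S^n$. For $M\in\Coh(S)$ define
\[
\cA_n(M)=\mathrm{pr}_{1*}(\cR_n\otimes M^{\boxtimes n})^{\Sigma_n}\in\Coh(\fN_n),
\]
and use the same symbol for its push-forward to $\fQ_n$. For a family $W$ of one-dimensional sheaves put $\cL_W=\det\Hom(Q,W)^{-1}$, where $Q$ is the universal zero-dimensional sheaf. This line bundle has weight zero at every graded point.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item The line bundle $\det\Hom(Q,Q')$ on $\fN_a\times\fN_b$ is trivial. On $\fN_a\times\M(\gamma)$ we have $\cL_{G\otimes K_S}\cong\cL_G$.
\item The object $\cA_n(M)$ is a summand of $\cA_1(M)^{*n}$. A triangle $M'\to M\to M''$ gives it a finite filtration with graded pieces $\cA_a(M'')*\cA_{n-a}(M')$.
\item We have $\mathbb D\cA_n(M)\cong\cA_n(M^\vee\otimes K_S[1])$. For a fixed sheaf $W$ with support divisor $C$, we have $\cA_n(M)\otimes\cL_W\cong\cA_n(M(-C))$.
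\item All heights of $\cA_n(M)$ are $\le0$, and $\CT_0(\cA_{a+b}(M))\cong\cA_a(M)\boxtimes\cA_b(M)$ on $\fQ_a\times\fQ_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complex $\Hom(Q,Q')$ is acyclic where the supports are disjoint. The complement of this locus has codimension two in a normal stack, which gives the first claim.

For the second, write $K_S$ as a difference of smooth connected curves of large degree in $\overline S$. For such a curve $\Gamma'$, the restriction of any twist of $G$ to $\Gamma'$ is pulled back from the smooth stack of zero-dimensional sheaves on $\Gamma'$. The same codimension argument applies to the product of this stack with $\fN_a$.

(2), (3) Associativity gives $\cR_a*\cR_b\cong\cR_{a+b}$. The sheaf $\cR_n$ is a push-forward from the stack of flags with graded pieces in $S\times B\mathbb G_m$. On that stack $\cL_W$ is $\cO(-C)^{\boxtimes n}$, and by (1) the dualizing complex is $(K_S[1])^{\boxtimes n}$. This computes $\cR_n\otimes\cL_W$ and $\mathbb D\cR_n$. These three isomorphisms are equivariant over the dense locus of distinct points, hence everywhere, as $\cR_n$ is Cohen--Macaulay. The claims follow by taking invariants. For the filtration, use the usual filtration of $M^{\boxtimes n}$.

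(4) The bound follows from Corollary~\ref{cor:hall}(1). By Corollary~\ref{cor:hall}(2), part (1) and induction, $\CT_0(\cR_{a+b})$ is an iterated extension of copies of $\cR_a\boxtimes\cR_b$ with permuted coordinates. So it is a Cohen--Macaulay sheaf, and it is determined by its restriction to the locus of disjoint supports. There the constant term is an \'etale pull-back. Hence $\CT_0(\cR_{a+b})$ is equivariantly the sheaf induced from $\cR_a\boxtimes\cR_b$ along $\Sigma_a\times\Sigma_b\subset\Sigma_{a+b}$.
\end{proof}

\subsection{Hecke operators}
Let $\Y$ be a product of stacks of pure sheaves, and let $W$ be the sum of some of their universal sheaves. We omit $W$ from the notation when it is zero. For $K\in\Coh(\Y\times\M(\beta,\chi))$ define
\[
\sH_n(K)=\sH_n^{M,W}(K)=m\bigl((K\boxtimes\cA_n(M))\otimes\cL_W\bigr)\big|_{\Y\times\M(\beta,\chi+n)} .
\]
Let $\fZ_n$ be the stack of sequences $0\to G'\to G\to Q\to0$ with $G$ pure and $Q\in\fQ_n$. Denote its maps to $G'$, $G$, $Q$ by $\pi'$, $\pi$, $r$. Both $\pi$ and $\pi'$ are projective, since $G\mapsto\mathcal Ext^1(G,\cO_S)$ exchanges them. Both $(\pi',r)$ and $(\pi,r)$ are quasi-smooth, with relative tangent complexes $\Hom(Q,G')[1]$ and $\Hom(G,Q)$. The right adjoint of $\sH_n$ is
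\begin{equation}\label{eq:adj}
\sH_n^R(K)=\pi'_*(\pi,r)^!\bigl((K\boxtimes\mathbb D\cA_n(M))\otimes\cL_W^{-1}\bigr).
\end{equation}
It preserves coherence, and its right adjoint $\sH_n^{RR}$ is again of this form.

For $\beta=\beta_1+\beta_2$ with $\beta_1,\beta_2\neq0$, let $\hgt_{\beta_1}(K)$ be the supremum of the heights at the points $G_1\oplus G_2$ with weights $(1,0)$ and $[G_1]=\beta_1$. Let $\CT_{\beta_1,u}$ be the collection of the functors $\CT_{(\beta_1,\chi_1),u}$, $\chi_1\in\bZ$. On $\Y\times\M(\gamma_1)\times\M(\gamma_2)$ put
\[
\sH_{n_1,n_2}=\sH_{n_2}^{M,W}\circ\sH_{n_1}^{M,W\oplus G_2},
\]
where $\sH_{n_i}$ acts on $G_i$ and the other sheaf is a parameter.

\begin{lemma}\label{lem:hecke}
The functors $\sH_n$, $\sH_n^R$, $\sH_n^{RR}$ do not increase $\hgt_{\beta_1}$, the norm, or the norm in any one variable. If $\hgt_{\beta_1}(K)\le u$, then $\CT_{\beta_1,u}(\sH_nK)$ and $\CT_{\beta_1,u}(\sH_n^RK)$ have finite filtrations with graded pieces
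\[
\sH_{n_1,n_2}\CT_{\beta_1,u}(K)\quad\text{and}\quad\sH_{n_1,n_2}^R\CT_{\beta_1,u}(K),\qquad n_1+n_2=n,
\]
respectively.
\end{lemma}

\begin{proof}
Each weight space of $\Hom(Q,G')$ and of $\Hom(G,Q)$ has rank zero. So the bounds follow from Lemmas~\ref{lem:ct} and~\ref{lem:kernel}(3),(4). The first filtration is Corollary~\ref{cor:hall}(2).

For the second, apply Lemma~\ref{lem:ct} to \eqref{eq:adj}. The graded pieces are given by \eqref{eq:adj} in each variable, with the extra twist
\[
\det\Hom(G_2,Q_1)^{-1}\cong\det\Hom(Q_1,G_2\otimes K_S).
\]
Only its pull-back to $\fN_{n_1}\times\fN_{n_2}$ matters. There it is $\det\Hom(Q_1,G_2')$ by Lemma~\ref{lem:kernel}(1), and this is the twist in $\sH_{n_1,n_2}^R$.
\end{proof}

\subsection{The case of an integral curve}
Let $C\subset S$ be a complete integral curve of class $\beta$. Let $\iota\colon\overline J^\chi\hookrightarrow\M(\beta,\chi)$ be the classical fiber over $C$. It is the stack of rank one torsion-free sheaves on $C$, and it is a local complete intersection.

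\begin{lemma}\label{lem:integral}
For each rank one torsion-free sheaf $F$ of degree $-v$ on $C$ there are simple sheaves $P_F^\chi$ of weight $v$ on $\overline J^\chi$, with the following properties.
\begin{enumerate}
\item Let $X$ be a bounded below complex of weight $v$ with coherent cohomology. If $\Hom(P^\chi_F,X)=0$ for all $F$, then $X=0$.
\item $\sH_n^M(\iota_*P_F^\chi)\cong\iota_*P_F^{\chi+n}\otimes\Sym^nR\Gamma(F\otimes M)$.
\item $(\sH_1^M)^R(\iota_*P_F^{\chi+1})\cong\iota_*P_F^\chi\otimes R\Gamma(F\otimes M)^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth point $c\in C$. For $l\gg0$, the map $a_l\colon C^{[l]}\to\overline J^\chi$ sending $Z$ to the appropriate twist $I_Z(bc)$ is smooth, and it is a projective bundle over the coarse space. Let $S^{[l]}\xleftarrow{\psi}X_l\xrightarrow{\varpi}S^l$ be the isospectral Hilbert scheme. By \cite{BKR,Ha}, the functor $\Psi_l=\varpi_*\psi^*$ is an equivalence from $\Coh(S^{[l]})$ to $\Coh(S^l/\Sigma_l)$.

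Let $P_F$ be the pull-back of Arinkin's sheaf under $G\mapsto\mathcal Hom_C(G,\cO_C)$. By \cite[Sections~4--5]{Ar}, in families of $F$ we have on $S^{[l]}$
\begin{equation}\label{eq:arinkin}
a_l^*P_F\cong(\psi_*\varpi^*F^{\boxtimes l})^{\mathrm{sign}}\otimes(\det\cO^{[l]})^{-1}=\Psi_l^{-1}(F^{\boxtimes l}).
\end{equation}
This is stated there for $v=0$. Replacing $F$ by $F(-vc)$ amounts to tensoring with $(G|_c)^{\otimes v}$. By \cite[Theorem~C]{Ar}, the family $P_F$ defines a Fourier--Mukai equivalence. It and its inverse preserve coherence and have finite amplitude. This gives simplicity and (1).

Let $\pi,\pi'$ now denote the projections from the stack of sequences $0\to G'\to G\to\cO_x\to0$ with $x\in S$. They are quasi-smooth of relative dimension one. Put $\mathsf e=(\pi,x)_*\pi'^*$.

The classical preimage of $C^{[l]}$ under $\pi$ is the nested Hilbert scheme $C^{[l,l+1]}$. It has the expected dimension $l+1$. Indeed the punctual nested Hilbert scheme of $S$ in lengths $(i-1,i)$ has dimension $i-1$ \cite{Ch}, so the locus where $x$ is singular has dimension at most $l$. Hence $\pi^{-1}(\overline J)$ is classical. By duality so is $\pi'^{-1}(\overline J)$, and the two coincide. Therefore $\mathsf e$, $\sH_1$ and $\sH_1^R$ commute with $\iota_*$ by base change.

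The same count shows that $C^{[l,l+1]}$ is the derived preimage of $C^{[l+1]}$ in $S^{[l,l+1]}$. So $a_l^*\mathsf e$ is computed by the correspondence $S^{[l+1]}\leftarrow S^{[l,l+1]}\to S^{[l]}\times S$. By \cite[Section~3]{Ha}, the structure sheaf of $X_l\times_{S^{[l]}}S^{[l,l+1]}$ has derived push-forward $\cO_{X_{l+1}}$. Thus $\Psi$ identifies this correspondence with restriction from $\Sigma_{l+1}$ to $\Sigma_l$.

By \eqref{eq:arinkin} we get $a_l^*\mathsf e(P_F)\cong a_l^*P_F\boxtimes F$ on $S^{[l]}\times S$. Both sides are sheaves, so this holds on $C^{[l]}\times S$. Since $a_l^*$ is fully faithful in weight $v$, we obtain, in families of $F$,
\[
\mathsf e(P_F^\chi)\cong P_F^{\chi+1}\boxtimes F .
\]
So Arinkin's equivalence identifies $\sH_1^M$ on $\overline J$ with tensor product by the perfect complex $F\mapsto R\Gamma(F\otimes M)$. This gives (3).

Iterating, $\mathsf e^n(\iota_*P_F)\cong\iota_*P_F\boxtimes F^{\boxtimes n}$. This sheaf is simple, so the $\Sigma_n$-action coming from $\cR_n$ differs from the permutation action by a character. Restrict to a line bundle $G$ and to smooth points of $C$. There both actions come from sheaves on the symmetric product, so the character is trivial. This gives (2).
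\end{proof}

\subsection{Vanishing and invertibility}
For $e\ge0$ and objects of weight $v$ on $\M(\beta,\chi)$, we consider two choices of $(M,N)$:
\begin{align*}
\text{(I)}\quad&M=\cO_S(-e\Gamma),&N&=v+\beta\cdot(e\Gamma+[W])+\tfrac12\beta\cdot(K_S+\beta);\\
\text{(II)}\quad&M=\cO_\Gamma(-e\Gamma)[-1],&N&=\beta\cdot\Gamma .
\end{align*}
On $\M(\gamma_1)\times\M(\gamma_2)$, let $N_1,N_2$ be these numbers for the two factors of $\sH_{n_1,n_2}$. The extra summand $G_2$ contributes $\beta_1\beta_2$ in case (I), so in both cases
\begin{equation}\label{eq:N}
N_1+N_2=N .
\end{equation}

\begin{thm}\label{thm:inv}
Fix $c\geq0$. In case \textup{(I)}, let $e$ be sufficiently large in terms of $\beta$, $[W]$ and $c$ only. Consider the objects $K\in\Coh(\Y\times\M(\beta,\chi))$ of weight $v$ with $\|K\|_\M\le c$. Then $\sH_n$ vanishes on them for $n>N$, and $\sH_N$ is an equivalence onto the category of such objects for $\chi+N$.
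\end{thm}

\begin{proof}
We use induction on $\Gamma\cdot\beta$. Let $\sZ$ be one of the functors $\sH_n$ with $n>N$, or the cone of the unit or of the counit of $(\sH_N,\sH_N^R)$. We must show that $\sZ K=0$.

The functor $\sZ$ has a right adjoint $\sZ^R$. Both satisfy the bounds of Lemma~\ref{lem:hecke}, and both preserve the property of vanishing along a given fiber over $\Y\times\rB$. By the triangle identity,
\begin{equation}\label{eq:retract}
\sZ K\text{ is a direct summand of }\sZ K',\qquad K'=\sZ^R\sZ K .
\end{equation}

\step1{The object $\sZ K$ vanishes over integral curves.}
Pass to a smooth chart of $\Y$. Fix a closed point $y$ of the chart and an integral curve $C$. Put $E^\chi=k_y\boxtimes\iota_*P_F^\chi$. By Lemma~\ref{lem:kernel}(3), the twist $\cL_W$ at $y$ amounts to replacing $M$ by $M'=M(-C')$, where $C'$ is the support divisor of $W_y$. In both cases $R\Gamma(F\otimes M')\cong k^N[-1]$; in case (I) this follows from Riemann--Roch and the size of $e$. By Lemma~\ref{lem:integral}(2),
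\[
\sH_nE^\chi=0\quad(n>N),\qquad \sH_NE^\chi\cong E^{\chi+N}[-N].
\]
By Lemmas~\ref{lem:kernel}(2) and~\ref{lem:integral}(3), the object $\sH_N^RE^{\chi+N}$ is a sum of copies of $E^\chi[N]$. By adjunction there is exactly one copy. The unit and counit on these objects are therefore non-zero endomorphisms of simple sheaves, so they are isomorphisms.

Thus $\sZ$ kills all the objects $E^\chi$. By adjunction and Lemma~\ref{lem:integral}(1), the $!$-restriction of $K'$ to the fiber over $(y,C)$ is zero. So $K'$ vanishes along this fiber, and by \eqref{eq:retract} so does $\sZ K$.

\step2{If $\sZ K\ne0$, then $\hgt_{\beta_1}(\sZ K)\ge-c'$ for some $\beta_1$, where $c'$ depends only on $\beta$ and $c$.}
Stratify using the multiple $\theta$ of $\Gamma$ with $d_\theta(\gamma)=0$, so that $U_0$ is the semistable locus. If $\sZ K$ vanishes over $U_0$, then $\hgt(\sZ K,\lambda)\ge-c$ somewhere. Otherwise we would have $\sZ K=j^{-c}(0)=0$.

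In the remaining case the support contains a semistable sheaf $G$, and by Step~1 its divisor is not integral. Such a sheaf is an extension of two non-zero pure sheaves $G_1,G_2$. For each class $\gamma_1$, the sheaves admitting such an extension form a constructible subset of the quasi-compact stack $U_0$. So finitely many classes suffice, and we may take $G_1\oplus G_2$ in a bounded family.

The support is closed, so it contains $G_1\oplus G_2$. Let $\nu=(1,0)$ be its grading. By \eqref{eq:ht},
\[
\hgt(\sZ K,\nu)+\hgt(\sZ K,-\nu)\ge-\dim\Ext^2(G_1\oplus G_2,G_1\oplus G_2)-\beta_1\beta_2 .
\]
Since $\hgt(\sZ K,-\nu)\le c$, this gives the claim. The constant does not depend on $\chi$, because tensoring with $\cO(\Gamma)$ leaves only finitely many values of $\chi$ to consider.

\step3{The induction step.}
Suppose that $\sZ K\neq0$. Take $\beta_1$ as in Step~2, and put $u=\hgt_{\beta_1}(\sZ K)\in[-c',c]$. Write $\CT_u=\CT_{\beta_1,u}$. Then $\hgt_{\beta_1}(K')\le u$, and $\CT_u(\sZ K')\ne0$ by \eqref{eq:retract}.

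By (A1) and (A2), all the constant terms below have norms in each of the two variables bounded in terms of $\beta$ and $c$. So the induction hypothesis applies to them. It shows that $\sH_{n_1,n_2}$, and hence its adjoint, vanishes unless $n_1\le N_1$ and $n_2\le N_2$. It also shows that $\mathsf F=\sH_{N_1,N_2}$ is an equivalence.

If $\sZ=\sH_n$ with $n>N$, then $\CT_u(\sZ K')=0$ by \eqref{eq:N} and Lemma~\ref{lem:hecke}, a contradiction. For the same reason, $\CT_u$ intertwines $\sH_N$ with $\mathsf F$, and $\sH_N^R$ with $\mathsf F^{-1}$, on objects with $\hgt_{\beta_1}\le u$.

If $\sZ$ is the cone of the unit, we have $\sH_N\sH_N^R\sH_NK'\cong\sH_NK'\oplus\sH_N\sZ K'$. Applying $\CT_u$ gives
\[
\mathsf F\CT_u(K')\cong\mathsf F\CT_u(K')\oplus\mathsf F\CT_u(\sZ K').
\]
These complexes are coherent, so the last summand is zero. This is again a contradiction. For the counit, use $\sH_N^R\sH_N\sH_N^R$ in the same way.
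\end{proof}

\subsection{The action on Eisenstein objects}

\begin{prop}\label{prop:eis}
The object $\sH_n^M(\Eis(E))$ has a finite filtration with graded pieces $\Eis(\sH_{l,n-l}E)$ for $0\le l\le n$.
\end{prop}

\begin{proof}
Let $X$ on $\M(\gamma_1)\times\fC(\beta_2,\chi_2+n)$ be the Hall product of $\widetilde E$ with $\cA_n(M)$ in the second variable. By associativity, $\sH_n^M(\Eis(E))$ is the restriction of $m(X)$ to pure sheaves.

We stratify the second factor with $\theta=\infty$. A point of the $l$-th center is $Q\oplus G$, with $Q$ of length $l$ and $G$ pure. Let $Q'\oplus G'$ be a graded subsheaf. There $\hgt(\widetilde E,\pm\lambda)\le0$, strictly for the upper sign if $Q'\ne0$. By Corollary~\ref{cor:hall} and Lemma~\ref{lem:kernel}(4), we have $\hgt(X,\pm\lambda)\le0$, and only $Q'=0$ contributes to $\CT_0(X)$. So $\CT_0(X)$ vanishes for $l>n$, and for $l\le n$ it is
\[
E_l=\sH_{n-l}^M\bigl((E\boxtimes\cA_l(M))\otimes\cL_{G_2}\bigr)\quad\text{on }\M(\gamma_1)\times\fQ_l\times\M(\beta_2,\chi_2+n-l).
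\]
Here the Hecke operator acts on $G_2$. For $l=0$ the same formula gives the restriction of $X$ to the open stratum.

Apply Lemma~\ref{lem:peel} to $X$ with $u=0$. The cone $K'$ is $\widetilde E_0$, and $D=D_n$. So $X$ is a finite extension of the Hall products of the objects $\widetilde E_l$ in the last two variables.

Now apply $m$, and use associativity to multiply the first two variables first. This preserves narrowness in the last variable, by Corollary~\ref{cor:hall}(1). On pure sheaves it turns $E_l$ into $\sH_{l,n-l}E$.
\end{proof}

\begin{thm}\label{thm:av}
There is a $\rB$-linear equivalence
\[
\Av\colon\cC(\beta,\chi)_v\xrightarrow{\ \sim\ }\cC(\beta,\chi+v-\kappa\cdot\beta)_v
\]
with the following properties.
\begin{enumerate}
\item It preserves $\|\cdot\|$. For each $c$ and each quasi-compact open $U$ there is a quasi-compact open $U'$ such that $\|K\|\le c$ and $K|_{U'}=0$ imply $\Av(K)|_U=0$. The same holds for $\Av^{-1}$.
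\item It maps the Eisenstein objects of type $((\beta_1,\chi_1),u)$ onto those of type $((\beta_1,\chi_1+u-\kappa\cdot\beta_1),u)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathsf A_e$ and $\tau_e$ be the functors $\sH_N$ in cases (I) and (II), with $W=0$. By Theorem~\ref{thm:inv}, $\tau_e$ is an equivalence on all bounded objects, and $\mathsf A_e$ is an equivalence on objects of norm $\le c$ for $e\gg0$. Apply Lemma~\ref{lem:kernel}(2) to
\[
\cO_\Gamma(-e\Gamma)[-1]\to\cO_S(-(e+1)\Gamma)\to\cO_S(-e\Gamma).
\]
By the vanishing in Theorem~\ref{thm:inv}, only one graded piece acts non-trivially on objects of norm $\le c$. Hence $\mathsf A_{e+1}\cong\tau_e\mathsf A_e$ on them.

So the functors $\tau_0^{-1}\cdots\tau_{e-1}^{-1}\mathsf A_e$ glue to an equivalence on $\cC(\beta,\chi)_v$, which raises $\chi$ by $v+\kappa\cdot\beta$. Choose a line bundle $\cO(2\kappa)$ of class $K_S+\beta$. We define $\Av$ by composing with the isomorphism $G\mapsto G(-2\kappa)$. Linearity over $\rB$ is checked in Subsection~\ref{subsec:linear}.

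Part (1) follows from Lemma~\ref{lem:hecke} and the projectivity of $\pi$ and $\pi'$. For (2), take $e\gg0$. By Theorem~\ref{thm:inv}, only the term $\Eis(\sH_{N_1,N_2}E)$ survives in Proposition~\ref{prop:eis}, and $\sH_{N_1,N_2}$ is invertible. In case (II) we have $N_1=\Gamma\cdot\beta_1$. In case (I),
\[
N_1=u-\tfrac12\beta_1\beta_2+\beta_1(e\Gamma+\beta_2)+\tfrac12\beta_1(K_S+\beta_1)=u+(e\Gamma+\kappa)\cdot\beta_1.\qedhere
\]
\end{proof}

\section{The Dolbeault geometric Langlands equivalence}
In this section we embed both sides of the conjecture in $\Ind\cC$, and deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:av}.

\subsection{Categories attached to half-planes}
Fix $\gamma$ and $v$, and write $\cC=\cC(\gamma)_v$. A set $\Pi$ of types $(\gamma_1,u)$ is a \emph{half-plane} if
\[
\{\ell>0\}\subset\Pi\subset\{\ell\ge0\},\qquad\ell(\gamma_1,u)=d_\theta(\gamma_1)+tu,
\]
for some real divisor $\theta$ and some $t\in\{0,1\}$. Put
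\[
\cI_\Pi=\{X\in\IndCoh(\M(\gamma))_v:\CT_{\gamma_1,u}(X)=0\text{ for all }(\gamma_1,u)\in\Pi\}.
\]

Call $D\in\cC$ \emph{$\Pi$-negligible} if there are maps $D\to D_i$ satisfying three conditions:
\begin{itemize}
\item each $D_i$ is a finite extension of Eisenstein objects with types in $\Pi$;
\item $\sup_i\|D_i\|<\infty$;
\item on each quasi-compact open substack, $D\to D_i$ is an isomorphism for $i\gg0$.
\end{itemize}
We view objects of $\Ind\cC$ as exact functors on $\cC^{\mathrm{op}}$, and let $\cJ_\Pi\subset\Ind\cC$ consist of those which vanish on $\Pi$-negligible objects. Let $\rho\colon\Ind\cC\to\IndCoh(\M(\gamma))_v$ be the continuous extension of the inclusion. Its right adjoint is $\rho^R(X)=\Hom(-,X)$.

\begin{thm}\label{thm:loc}
The functors $\rho$ and $\rho^R$ restrict to mutually inverse equivalences $\cJ_\Pi\simeq\cI_\Pi$.
\end{thm}

\begin{proof}
We use the stratifications for $\theta+a\Gamma$ with $a\gg0$. Their open strata $U^a$ are quasi-compact and exhaust $\M(\gamma)$. On the other strata of $\M(\gamma)$ we have $d_\theta(\gamma_+)>a$, so
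\begin{equation}\label{eq:far}
(\gamma_+,u)\in\Pi\quad\text{for all }u\ge-a .
\end{equation}
By (W1), for $X\in\cI_\Pi$ we get
\begin{equation}\label{eq:local}
\Hom(K,X)=\Hom_{U^a}(K,X)\quad\text{if }\hgt(K,-\lambda)\le a\text{ on all centers}.
\end{equation}
For $A\in\Coh(U^a)_v$, the objects $j^nA$ lie in $\cC$ by Corollary~\ref{cor:ext}(1), and they form an inverse system. For every $F\in\Ind\cC$ we have
\begin{equation}\label{eq:rho}
\Hom_{U^a}(A,\rho F)=\varinjlim_nF(j^nA).
\end{equation}
Indeed both sides are continuous in $F$, and they agree for $F\in\cC$ by (W1).

\step1{If $X\in\cI_\Pi$, then $\rho^RX\in\cJ_\Pi$ and $\rho\rho^RX\cong X$.}
Let $\Eis(E)$ have type $(\gamma_1,u)\in\Pi$. Then
\[
\Hom(\Eis(E),X)=\Hom(\widetilde E,\overline{\CT}_{\gamma_1,u}X).
\]
The second argument vanishes where $G_2$ is pure. For $l\ge1$ and $u'\ge0$, the type $(\gamma_1+(0,l),u+u')$ lies in $\Pi$. So by (A1), the constant terms of the second argument along the torsion strata vanish for $u'\ge0$. By (W1) the $\Hom$ is zero.

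Together with \eqref{eq:local}, this shows that $\rho^RX$ kills negligible objects. The counit is an isomorphism by \eqref{eq:rho} and \eqref{eq:local}.

\step2{If $F\in\cJ_\Pi$, then $F\cong\rho^R\rho F$.}
Let $K\in\cC$ and $a,n>\|K\|$. By (W1) there is a map $j^n(K|_{U^a})\to K$. Its cone is bounded, vanishes on $U^a$, and has $\hgt(\,\cdot\,,-\lambda)\le a$.

Apply Lemma~\ref{lem:peel} to this cone repeatedly, for decreasing values $u\ge-a$. Each object $D$ so obtained is $\Pi$-negligible by \eqref{eq:far}. What remains is $j^{-a}(0)=0$. Thus $F(K)=F(j^n(K|_{U^a}))$. By \eqref{eq:rho} we get $F(K)=\Hom_{U^a}(K,\rho F)$ for all large $a$, which proves the claim.

\step3{If $F\in\cJ_\Pi$, then $\rho F\in\cI_\Pi$.}
Let $(\gamma_1,u)\in\Pi$. Take $A_i\in\Coh(U_i^a)$, where $U^a_i\subset\M(\gamma_i)$ is the open stratum. Let $A_1$ have weight $u-\frac12\beta_1\beta_2$, and let the total weight be $v$. External products generate $\IndCoh(U_1^a\times U_2^a)$ by \cite{DG}. So it suffices to show that $\Hom(A_1\boxtimes A_2,\CT_{\gamma_1,u}\rho F)=0$ for $a\gg0$.

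Extend $A_1$ to $\M(\gamma_1)$ and $A_2$ to $\fC(\gamma_2)$, and put
\[
K_n=(j^nA_1*j^nA_2)|_{\M(\gamma)}\in\cC .
\]
For $K\in\cC$ and $n\gg0$ we have $\Hom(K_n,K)=\Hom(A_1\boxtimes A_2,\CT_{\gamma_1,u}K)$. To see this, apply (W1) with (A1) to the strata of the second factor, and then with (A2) to those of the first. By continuity,
\[
\Hom(A_1\boxtimes A_2,\CT_{\gamma_1,u}\rho F)=\varinjlim_nF(K_n).
\]

It remains to see that $F(K_n)=0$. By Lemma~\ref{lem:peel}, $j^nA_2$ is a finite extension of $j^0A_2$ and of objects $D$ with parameters $u'\ge0$. The object $j^0A_2$ is narrow by Corollary~\ref{cor:ext}(2). So $j^nA_1*j^0A_2$ is an Eisenstein object of type $(\gamma_1,u)$.

Each $D$ is approximated by extensions of objects $m(\widehat E)$. By associativity and Lemma~\ref{lem:hat}, $j^nA_1*m(\widehat E)$ is an Eisenstein object of type
\[
(\gamma_1+\gamma_+,\ u+u'-\tfrac12\beta_1\beta_+).
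\]
Since $d_\theta(\gamma_+)>a\,\Gamma\cdot\beta_+$, this type has $\ell>0$ once $a$ is large. The Hall product with $j^nA_1$ preserves uniform bounds by Corollary~\ref{cor:hall}(1), and it preserves convergence because $p$ is projective. So $j^nA_1*D$ is $\Pi$-negligible, and $F(K_n)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $\delta=\theta_w+\kappa$ and $v=w_\beta-\chi$. Then $\Av$ maps $\cC(\beta,\chi)_v$ to $\cC(\beta,w)_v$. Its action on types carries the half-plane
\[
\Pi_1=\{d_\delta(\gamma_1)+u>0\}\quad\text{onto}\quad\Pi_0=\{d_{\theta_w}(\gamma_1)>0\}.
\]
By Theorem~\ref{thm:av}, it identifies the corresponding negligible objects. So Theorem~\ref{thm:loc} gives an equivalence
\begin{equation}\label{eq:equiv}
\rho\circ\Av^{-1}\circ\rho^R\colon\cI_{\Pi_0}\xrightarrow{\ \sim\ }\cI_{\Pi_1}.
\end{equation}
It is $\rB$-linear: $\rho$ and $\Av$ are linear, and $\rho^R$ is linear because perfect complexes on $\rB$ are dualizable.

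\step1{Identification of the two sides.}
Let $j$ be the inclusion of $\M(\beta,w)^{\sst}$, which is the open stratum for $\theta_w$. A sheaf with a subsheaf such that $d_{\theta_w}>0$ is unstable, so the image of $j_*$ lies in $\cI_{\Pi_0}$. Conversely, (W1) shows that every $X\in\cI_{\Pi_0}$ equals $j_*j^*X$. Hence
\[
\cI_{\Pi_0}\simeq\IndCoh(\M(\beta,w)^{\sst})_v .
\]

By Lemma~\ref{lem:ct}(1), the category $\cI_{\Pi_1}$ contains $\IndL(\M(\beta,\chi))_{-d_\delta}$. By \eqref{eq:subadd}, the two have the same coherent objects. To prove that they are equal, it suffices to show that \eqref{eq:equiv} sends each generator $j_*A$, with $A$ coherent, to a coherent object.

By (W1), $\rho^Rj_*A$ is the ind-object $(j^{-n}A)_n$. So the image of $j_*A$ is
\begin{equation}\label{eq:formula}
\varinjlim_n\Av^{-1}(j^{-n}A).
\end{equation}
The fiber of $j^{-n+1/2}A\to j^{-n}A$ is an object $D$ as in Lemma~\ref{lem:peel}. Its approximations $D_i$ are built from Eisenstein objects with types $(\gamma_+,-n)\in\Pi_0$. So the objects $\Av^{-1}D_i$ are built from Eisenstein objects with $d_\delta(\gamma_1)>n$. For large $n$ these vanish on a given quasi-compact open substack, and by Theorem~\ref{thm:av}(1) so does $\Av^{-1}D$. Thus \eqref{eq:formula} stabilizes locally, and it is coherent.

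\step2{The theta twists.}
Define $\Phi$ as the composition of three functors: tensor product with $\det R\Gamma(G(2\kappa))$, the equivalence \eqref{eq:equiv}, and tensor product with $\det R\Gamma(G)$. The first changes the weight $-\chi_\beta$ into $v$. The last changes the twist $-d_\delta$ into $\delta$. So $\Phi$ is the required equivalence, and it identifies the compact objects.

The three functors together match a type $((\beta_1,\chi_1),u)$ on $\M(\beta,\chi)$ with the type
\begin{equation}\label{eq:rotate}
\bigl((\beta_1,\ u-\kappa\cdot\beta_1),\ -\chi_1-\kappa\cdot\beta_1\bigr)\quad\text{on }\M(\beta,w).
\end{equation}

\step3{Quasi-BPS categories.}
If $d_{\theta_w}(\gamma_1)=0$, then an extension with subsheaf of class $\gamma_1$ is semistable exactly when both of its ends are. So a coherent $A$ lies in $\bT^-$ if and only if $\CT_{\gamma_1,u}(j_*A)=0$ whenever $d_{\theta_w}(\gamma_1)=0$ and $u>-(\theta_\chi+\kappa)\cdot\beta_1$.

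Adding these types to $\Pi_0$ gives a half-plane again, so Theorem~\ref{thm:loc} applies to it. Put $d=d_{\theta_\chi}$. By \eqref{eq:rotate}, $A\in\bT^-$ if and only if $X=\Phi(A)$ satisfies
\begin{equation}\label{eq:strict}
\hgt^\delta(X,\nu)<0\quad\text{at all }G_1\oplus G_2\text{ with weights }(1,0)\text{ and }d(G_1)<0 .
\end{equation}

Stratify $\M(\beta,\chi)$ using $\theta_\chi$. Condition \eqref{eq:strict} for $G_1=G_-$ gives $\hgt^\delta(X,-\lambda)<0$. By (W1), morphisms from $X$ to any object of the limit category can then be computed on the semistable locus. So $X\in j_!\bT^+$.

Conversely, extend an object of $\bT^+$ to $X$ with $\hgt^\delta(X,\lambda)\le0$ and $\hgt^\delta(X,-\lambda)<0$ on all centers. On each $U_n$ this is the extension $j^{\delta+\varepsilon d,0}$, for all small $\varepsilon>0$. The function $d$ vanishes on summands of semistable sheaves. So Proposition~\ref{prop:max} gives $\hgt^\delta(X,\nu)\le\varepsilon d(\nu)$. Hence $X$ lies in the limit category and satisfies \eqref{eq:strict}. As above, it is the $j_!$-extension of the given object. Therefore $\Phi(\bT^-)=j_!\bT^+$.

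\step4{Nilpotent singular supports.}
A singular direction at $G$ is a map $z\colon G\to G\otimes K_S$. We use the estimates for singular supports under $f^!$ and $f_*$ in \cite[Proposition~7.1.3]{AG}. If $z$ preserves a subsheaf $G'$ of finite colength in a pure sheaf $G$, then it is nilpotent on $G$ exactly when it is nilpotent on $G'$. So $\sH_n$ and $\sH_n^R$, and hence $\Av^{\pm1}$, preserve nilpotent singular support.

On a stratum, $z$ always preserves $G_+$, and it is nilpotent exactly when it is so on $G_+$ and $G_-$. Also $q$ is smooth there. So $p_*q^*$ and $\CT$ both preserve nilpotent singular support. It follows that $\CT$ commutes with the right adjoint projection $K\mapsto K_\cN$ onto $\IndCoh_\cN$.

Let $K$ lie in a window (W2), and let it have nilpotent singular support off the stratum. The cone of $K_\cN\to K$ is supported on the stratum, and by (W1) it receives no maps from $K$. So $K$ is a summand of $K_\cN$. Thus window extensions preserve nilpotent singular support, and by \eqref{eq:formula} so does $\Phi$.

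For the inverse, let $X\in\cI_{\Pi_1}$ be coherent with nilpotent singular support. By \eqref{eq:local} and (W1), every map to $X$ from an object of $\cC$ factors through $j^{-a}(X|_{U^a})$ for $a\gg0$. So $\rho^RX$ is a filtered colimit of objects with nilpotent singular support, and the same is true of $\rho\Av\rho^RX$. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:higgs}]
Take $S=\mathrm{Tot}_C(\Omega_C)$ and $\beta=r[C]$, and use the spectral correspondence as in \cite{T4}. The degrees and weights differ from those of Theorem~\ref{thm:main} by multiples of $r$, which do not change the categories up to equivalence \cite[Remark~2.14]{T1}. The categories with nilpotent singular support are compactly generated \cite[Theorems~7.18, 7.19]{PT}, so the equivalence $\Coh_\cN\simeq\LL_\cN$ suffices.
\end{proof}

\section{Some auxiliary results}

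\subsection{Proof of Lemma~\ref{lem:ct}}\label{subsec:ct}
Locally $\X=X/G$, and $q$ is the map $X^+/P\to X^0/L$. Here $X^+$ and $X^0$ are the attracting and fixed loci of a cocharacter, and $P$, $L$ are the corresponding subgroups.

Thus $q_*$ is an affine push-forward followed by the cohomology of a unipotent group. It is conservative on $\QCoh(\fS)$. The algebra $q_*\cO$ has weights $\le0$, and its weight zero part is $\cO_Z$. It follows that pull-backs from $Z$ generate $\QCoh(\fS)$, and that
\[
q_*(Y\otimes E)=q_*Y\otimes_{q_*\cO}q_*E\qquad(Y\in\IndCoh(\fS),\ E\in\QCoh(\fS)).
\]
The bar resolution now gives:
\begin{equation}\label{eq:tensor}
\text{upper bounds for the weights of $q_*Y$ and $q_*E$ add up to one for $q_*(Y\otimes E)$.}
\end{equation}
If $E$ is perfect and $E|_Z$ has weights $\le a$, then $E$ is filtered by the pull-backs of the weight summands of $E|_Z$ \cite[Section~1]{HL}. So $q_*E$ has weights $\le a$.

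\smallskip\noindent
(2) Let $f_\fS\colon\fS'\to\fS$ be the induced map. For a quasi-smooth map, $f^*$ and $f^!$ differ by the shifted determinant of the tangent complex. Hence
\[
p'^!f^*K=f_\fS^*p^!K\otimes\det\bT_f^{<0}[-\operatorname{rank}\bT_f^{<0}].
\]
Factor $f_\fS$ through $g\colon\fS'\to\fS\times_ZZ'$. The push-forward to $Z'$ of the cone of $\cO\to g_*\cO$ has negative weights. The claim follows from the projection formula for $g$, from \eqref{eq:tensor}, and from base change along $f_Z$.

\smallskip\noindent
(3) By base change, $\CT(f_*K)$ is the push-forward of the $!$-pull-back $Y$ of $K$ to $\mathfrak W=\fS\times_\X\X'$. Embed $\X'$ in a projective bundle over $\X$. The Bia\l ynicki-Birula decomposition shows that the maps $i_\alpha\colon\fS'_\alpha\to\mathfrak W$ form a finite stratification by locally closed substacks. So $Y$ is filtered by its local cohomologies along them.

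By \cite[Volume~II, Chapter~9, Section~5]{GR}, each local cohomology has an exhaustive filtration with graded pieces
\[
i_{\alpha*}\bigl(i_\alpha^!Y\otimes\Sym^n(\bT_{i_\alpha}[1])\bigr),\qquad n\ge0 .
\]
The restriction of $\bT_{i_\alpha}[1]$ to $Z'_\alpha$ is $\bT_f^{<0}$. By \eqref{eq:tensor}, the $n$-th piece contributes weights $\le a-n$. The piece $n=0$ contributes $f_{\alpha*}\CT(K)$.

\smallskip\noindent
(1) Locally, write $X$ as the zero locus of an equivariant map $X'\to V$, with $X'$ smooth and affine. Then
\[
X\times_{X'}X'^+=X^+\times V^{<0}[-1].
\]
The $!$-restriction of $K$ to this scheme is coherent. Let $K'$ be its push-forward to $X^+$. Then $p^!K$ has an exhaustive filtration with graded pieces $K'\otimes\Sym^n(V^{<0}[-2])$. So the weights of $\CT(K)$ are bounded above, and each weight summand is coherent.

For $\X=V[-1]/T$, the same computation identifies the top summand of $\CT(K)$ with the top weight part of $K_x$. In general, let $a$ be the largest weight such that $\nu$ lies in the support of $\CT(K)_a$. Shrink $Z$ around $\nu$, and apply (2) to a regularization $f$. It gives
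\[
\mathrm{wt}^{\max}_\nu(K_x)=a+c_1(\bT_f^{<0})=a+c_1\bigl((V^\vee)^{\nu>0}\bigr)+\eta .
\]
Thus $\hgt(K,\nu)=a+\eta/2$. \qed

\subsection{Linearity over the base}\label{subsec:linear}
The scheme $\rB$ is open in the derived stack of maps $\overline S\to\mathbb A^1/\mathbb G_m$. A family $G$ of pure sheaves is a perfect complex of rank zero and amplitude $[-1,0]$. Its image $\operatorname{div}G$ in $\rB$ is the line bundle $\det G$ with its canonical section.

Let $\mathfrak U\to\fQ_n\times\overline S$ be the stack of triangles $G'\to G\to Q_x$ of perfect complexes on the base, where $G$ and $G'$ have rank zero and amplitude $[-1,0]$. Here $Q_x$ is the fiber of the universal sheaf. The relative tangent complex $\Hom(G,G')[1]$ lies in degrees $\le0$, so this map is smooth.

Hence $\mathfrak U\times_{\fQ_n}\fN_n$ has classical normal charts. On it, the canonical isomorphism $\operatorname{div}G'\cong\operatorname{div}G$ over the locus $Q_x=0$ extends uniquely, because the complement has codimension two. Pulling back, the two maps from $\fZ_n\times_{\fQ_n}\fN_n$ to $\rB$ are identified. So every object of $\Coh(\fN_n)$ defines a $\rB$-linear Hecke operator, functorially.

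We also need compatibility with composition. Let $\fN_{a,b}$ be the stack of extensions over $\fN_a\times\fN_b$. The push-forward of its structure sheaf to $\fQ_{a+b}$ is the discrete normal algebra $\cR_{a+b}^{\Sigma_a\times\Sigma_b}$. So $\fN_{a,b}$ maps to $\fN_{a+b}$.

On $\mathfrak U\times_{\fQ_{a+b}}\fN_{a,b}$ we now have two isomorphisms $\operatorname{div}G'\cong\operatorname{div}G$: the composite one, and the one coming from $\fN_{a+b}$. They are sections of an affine morphism pulled back from $\mathfrak U$. So they can be compared after replacing $\fN_{a,b}$ by the relative spectrum of the above algebra. That stack is classical and normal, and the two isomorphisms agree on a dense open substack. Hence they are equal.

It follows that the filtration of Lemma~\ref{lem:kernel}(2) is a filtration of $\rB$-linear functors. So the isomorphisms $\mathsf A_{e+1}\cong\tau_e\mathsf A_e$ in the proof of Theorem~\ref{thm:av} are $\rB$-linear. Tensoring $G$ with a line bundle does not change $\operatorname{div}G$. Therefore $\Av$ is $\rB$-linear.

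\end{document}
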